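\documentclass[12pt]{amsart}

\title{Dense ball packings in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
We prove that $n$-dimensional hyperbolic space can be packed by balls of radius $R$ with density at least $c_ne^{-R}$, where $c_n=n^{-n/2}e^{O(n)}$ is explicit. In high dimensions, previous lower bounds were within a polynomial factor of the covering bound, which decays like $e^{-(n-1)R}$. Our packings beat the covering bound by a factor exponential in $n$ whenever $R\geq\frac12\log n-1$, and by a super-polynomial factor once $R-\frac12\log\log n\to\infty$. We also show that the rate $e^{-R}$ is attained by periodic packings of real, complex and quaternionic hyperbolic spaces.
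\end{abstract}

\maketitle

\section{Introduction}

Consider a random packing of hyperbolic space $\HH^n$ by balls of radius $R$ whose law is invariant under isometries. Its \emph{density} is the probability that a given point is covered, and the \emph{optimal density} $\Delta_n(R)$ is the supremum of these probabilities. This definition is due to Bowen and Radin \cite{BR}. It includes periodic packings with their usual density, and it replaces the Euclidean definition by limits over large balls, which behaves badly in negative curvature. Upper bounds on $\Delta_n(R)$ come from the work of B\"or\"oczky \cite{Bor} and of Cohn and Zhao \cite{CZ}, who proved that $\Delta_n(R)\leq 2^{-(0.599+o(1))n}$ for every radius.

Write $V_n(R)$ for the volume of a ball of radius $R$ in $\HH^n$. The \emph{covering bound}, which is the counterpart of the Minkowski and Gilbert--Varshamov bounds, is the inequality
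\begin{equation}\label{eq:covering}
\Delta_n(R)\geq \frac{V_n(R)}{V_n(2R)}.
\end{equation}
Up to an absolute constant factor, its right-hand side is $(2\cosh R)^{-(n-1)}$. A basic problem in the theory of packings is to decide whether such bounds can be improved by a factor exponential in the dimension. In Euclidean space the known gains are polynomial (see for instance \cite{CJMS,Klartag}). In hyperbolic space, the best result we know of is that of Gil Fern\'andez, Kim, Liu and Pikhurko \cite{FKLP}, who gained a factor of order $n(R+\log n)$ over \eqref{eq:covering} as $n\to\infty$.

We solve this problem for hyperbolic balls whose radius is at least about $\frac12\log n$. For such balls, the covering bound turns out to be very far from the truth.

\begin{thm}\label{thm:main}
For every $n\geq4$ and every $R>0$ we have
\begin{equation}\label{eq:main}
\Delta_n(R)\geq \frac{V_n(R)}{7n\,(\sqrt2\sinh R)^n}.
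\end{equation}
\end{thm}

Estimating the volume of a ball puts this in two forms which are easier to compare with \eqref{eq:covering}. Throughout the paper, we set
\[
\lambda=\frac{4\pi e\cosh^2R}{n}.
\]

\begin{cor}\label{cor:main}
For every $n\geq4$ and every $R>0$ we have
\begin{equation}\label{eq:absolute}
\Delta_n(R)\geq \frac{1}{14\,n^{3/2}}\left(\frac{\pi e}{n}\right)^{n/2}\frac1{\cosh R}
\end{equation}
and
\begin{equation}\label{eq:relative}
\Delta_n(R)\geq \frac{\lambda^{n/2-1}}{n^{5/2}}\cdot\frac{V_n(R)}{V_n(2R)}.
\end{equation}
\end{cor}

If $R\geq\frac12\log n-1$, then $\lambda\geq\pi/e>1$, so the gain in \eqref{eq:relative} is at least exponential in $n$. At $R=\log n$ it exceeds $n^{n/2}$ in large dimensions. If $n$ and $R/\log n$ both tend to infinity, then \eqref{eq:absolute} gives $\Delta_n(R)=e^{-o(nR)}$, whereas \eqref{eq:covering} and \cite{FKLP} give only $e^{-(1+o(1))nR}$. On this scale, it is therefore the trivial upper bound $\Delta_n(R)\leq1$ which is sharp.

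Improvements on the rate of decay in $R$ were available in low dimensions. In the plane, regular triangulations give densities tending to $3/\pi$. Congruence covers of suitable arithmetic $n$-manifolds have systole at least $\frac{8}{n(n+1)}\log(\vol)-O(1)$, by Katz, Schaps and Vishne \cite{KSV} for $n=3$ and by Murillo \cite{Murillo} in general. This yields densities of order $e^{(n-1-n(n+1)/4)R}$, which matches our rate when $n=3$ and beats the covering bound only when $n\leq5$.

The idea behind Theorem \ref{thm:main} is to go up one dimension. The null vectors of an integral Lorentzian lattice define a packing of $\HH^{n+1}$ by horoballs, and we cut this packing with a random hyperplane. The density is then computed by averaging over lattices in the manner of Siegel \cite{Siegel}.

For small radii, inequality \eqref{eq:main} is weaker than the covering bound. One can then start from too many balls and remove the overlaps. Integrality makes overlaps unusually rare, which gives the following estimate.

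\begin{thm}\label{thm:small}
If $\cosh^2R\leq n/20$, then
\[
\Delta_n(R)\geq\frac{\exp(5\cosh^2R)}{2n^4}\cdot\frac{V_n(R)}{V_n(2R)}.
\]
\end{thm}

When $\cosh^2R\geq n/20$ we have $\lambda>1.7$ and \eqref{eq:relative} takes over. Together, the two results give a super-polynomial gain whenever $R-\frac12\log\log n\to\infty$. They give nothing new if $R$ stays bounded as $n\to\infty$, and that case remains open.

The packings above come from a random construction. If we give up control of the dependence on $n$, then the rate $e^{-R}$ can be realized by a single ball in a closed manifold, and not only in constant curvature. We normalize complex and quaternionic hyperbolic spaces so that their sectional curvatures fill the interval $[-4,-1]$.

\begin{thm}\label{thm:closed}
Let $Y$ be the real, complex or quaternionic hyperbolic $n$-space, where $n\geq2$. There is a constant $c_Y>0$ such that for every $R\geq1$, some closed manifold $M$ covered by $Y$ contains an embedded open ball $B$ of radius $R$ with
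\[
\vol(B)\geq c_Y\,e^{-R}\vol(M).
\]
\end{thm}

In the real case, these balls have radius at least $\frac1n\log\vol(M)-O(1)$, while no embedded ball can have radius greater than $\frac1{n-1}\log\vol(M)+O(1)$.

Theorem \ref{thm:main} and its corollary are proved in Section \ref{sec:main}, Theorem \ref{thm:small} in Section \ref{sec:small}, and Theorem \ref{thm:closed} in Section \ref{sec:closed}. Section \ref{sec:questions} lists what we were unable to decide.

\section{Proof of the density bound}\label{sec:main}

Let us fix some notation. Suppose that $X$ is a random subset of $\HH^n$ with isometry-invariant law, whose points are separated by some fixed positive distance. The expected number of points of $X$ in a Borel set $A$ is then $\rho\vol(A)$ for a constant $\rho$ called the \emph{intensity} of $X$. If the points of $X$ are at distance at least $2R$ from each other, then the balls of radius $R$ around them form a packing of density $\rho V_n(R)$.

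Let $n\geq4$ and equip $\RR^{n+2}$ with the form
\[
\ip uv=-u_0v_0+u_1v_1+\dots+u_{n+1}v_{n+1}.
\]
Let $\calC=\{u:\ip uu=0,\ u_0>0\}$ be the future light cone and let $G$ be the group of linear maps preserving the form and $\calC$. We write $\mathbf e=(0,\dots,0,1)$ and use the model
\[
\HH^n=\{x\in\mathbf e^\perp:\ip xx=-1,\ x_0>0\},\qquad \cosh d(x,x')=-\ip x{x'}.
\]
The stabilizer of $\mathbf e$ in $G$ is the isometry group of $\HH^n$. Each $u\in\calC$ with $\ip u{\mathbf e}>0$ can be written uniquely as
\begin{equation}\label{eq:coordinates}
u=t(x+\mathbf e)\quad\text{with } t>0\text{ and } x\in\HH^n.
\end{equation}

The subgroup $G_\ZZ$ of integer matrices has finite covolume in $G$ \cite{BHC}. Choose $gG_\ZZ$ according to the invariant probability measure on $G/G_\ZZ$ and put $\Lambda=g\ZZ^{n+2}$. This is a random lattice with $G$-invariant law, on which the form is integral and unimodular. Let $\calP$ be the set of primitive vectors of $\Lambda$ that lie in $\calC$. For $\tau>0$, we define
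\[
X_\tau=\{x\in\HH^n: t(x+\mathbf e)\in\calP\text{ for some }t\in(0,\tau]\}.
\]
The law of $X_\tau$ is invariant under isometries of $\HH^n$. By primitivity, each point of $X_\tau$ comes from exactly one vector in $\calP$.

\begin{lem}\label{lem:gap}
Let $x,x'\in X_\tau$ be distinct points coming from $u,u'\in\calP$. Then $-\ip u{u'}$ is a positive integer and
\[
-\ip u{u'}\leq2\tau^2\sinh^2\left(\frac{d(x,x')}2\right).
\]
\end{lem}

\begin{proof}
The number $\ip u{u'}$ is an integer because $u,u'\in\Lambda$. In the coordinates \eqref{eq:coordinates},
\[
-\ip u{u'}=tt'\big(\cosh d(x,x')-1\big)=2tt'\sinh^2\left(\frac{d(x,x')}2\right).\qedhere
\]
\end{proof}

\begin{rem}
A vector $u\in\calC$ determines the horoball $\{z\in\HH^{n+1}:-\ip zu<1/\sqrt2\}$, as in \cite{EP}. The horoballs given by $\calP$ are disjoint and generalize the Ford circles. The one given by $t(x+\mathbf e)$ meets $\HH^n$ in the ball $\{z:\sqrt2\,t\cosh d(x,z)<1\}$, so $X_\tau$ consists of centers of large cross-sections.
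\end{rem}

Next, we need to know how many points $X_\tau$ has. Let $\mu$ be the measure on $\calC$ defined by $\mu(A)=\EE\,|\calP\cap A|$.

\begin{lem}\label{lem:mean}
There is a constant $\sigma=\sigma_n\geq1/7$ such that $d\mu=\sigma\,t^{n-1}\,dt\,d\vol(x)$ in the coordinates \eqref{eq:coordinates}. In particular, the intensity of $X_\tau$ is $\sigma\tau^n/n$.
\end{lem}

\begin{proof}
Distinct vectors $u,u'\in\calP$ are not proportional, so $\ip u{u'}\leq-1$. A compact subset of $\calC$ can be covered by finitely many sets in which $|\ip u{u'}|<1$ for all $u$ and $u'$, so it contains a bounded number of elements of $\calP$. Hence $\mu$ is a $G$-invariant Radon measure. So is the measure $\mu_0$ obtained by restricting
\[
\lim_{\varepsilon\to0}\frac1{2\varepsilon}\mathbf 1_{\{|\ip uu|\leq\varepsilon\}}\,du
\]
to $\calC$. As $G$ is transitive on $\calC$, we have $\mu=a\mu_0$ for some $a\geq0$. If we write $u=rx+t\mathbf e$ with $r>0$ and $x\in\HH^n$, then $du=r^n\,dr\,dt\,d\vol(x)$ and $\ip uu=t^2-r^2$. It follows that $d\mu_0=\frac12t^{n-1}\,dt\,d\vol(x)$, and it remains to bound $\sigma=a/2$ from below.

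We use the classical asymptotic formula for the zeros of a quadratic form in at least five variables \cite[Theorem 5]{HB}. For every smooth function $w$ with compact support in $\RR^{n+2}\setminus\{0\}$ that vanishes on $-\calC$, it states that
\begin{equation}\label{eq:circle}
\lim_{T\to\infty}T^{-n}\sum_{u\in\ZZ^{n+2}\cap\calC}w(u/T)=\mathfrak S\int w\,d\mu_0,
\end{equation}
where the singular series is
\[
\mathfrak S=\sum_{m=1}^\infty\frac1{m^{n+2}}\sum_{b\in(\ZZ/m\ZZ)^\times}S(b,m)^{n+1}S(-b,m),\qquad S(b,m)=\sum_{y\in\ZZ/m\ZZ}e^{2\pi i by^2/m}.
\]
The sum in \eqref{eq:circle} is $O(T^n)$ for all $T>0$. By M\"obius inversion, restricting it to primitive vectors therefore divides the limit by $\zeta(n)$.

Fix such a function $w\geq0$ with $\int w\,d\mu_0=1$. Applying the above to $w\circ g$, we find that
\[
T^{-n}\sum_{u\in\calP}w(u/T)\longrightarrow\frac{\mathfrak S}{\zeta(n)}
\]
for every $g\in G$. The expectation of the left-hand side is equal to $a$ for all $T$, since $\mu_0$ is homogeneous of degree $n$. Fatou's lemma gives $a\geq\mathfrak S/\zeta(n)$.

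Finally, the Gauss sum $S(b,m)$ has modulus $\sqrt m$ if $m$ is odd, $0$ if $m\equiv2\bmod4$, and $\sqrt{2m}$ if $4\mid m$. In the last case there are at most $m/2$ choices for $b$. Thus
\[
|\mathfrak S-1|\leq\sum_{m\geq3\text{ odd}}m^{-n/2}+\sum_{4\mid m}(m/2)^{-n/2}=\zeta(n/2)-1.
\]
Since $n\geq4$, we conclude that $\sigma\geq(2-\zeta(2))/(2\zeta(4))>1/7$.
\end{proof}

The main result follows by combining the two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\tau=1/(\sqrt2\sinh R)$. By Lemma \ref{lem:gap}, distinct points of $X_\tau$ are at distance at least $2R$. By Lemma \ref{lem:mean}, the intensity of $X_\tau$ is at least $\tau^n/(7n)$.
\end{proof}

To compare this with the covering bound, let $\kappa_n$ be the volume of the Euclidean unit ball, so that $V_n(r)=n\kappa_n\int_0^r\sinh^{n-1}s\,ds$. The derivative of $\sinh^nr/\cosh r$ is $(n-\tanh^2r)\sinh^{n-1}r$, whence
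\begin{equation}\label{eq:volume}
\kappa_n\frac{\sinh^nr}{\cosh r}\leq V_n(r)\leq\frac n{n-1}\,\kappa_n\frac{\sinh^nr}{\cosh r}.
\end{equation}
Moreover, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\kappa_n\geq\frac{e^{-1/(6n)}}{\sqrt{\pi n}}\left(\frac{2\pi e}n\right)^{n/2}\geq\frac1{2\sqrt n}\left(\frac{2\pi e}n\right)^{n/2}.
\end{equation}
Put $W=\kappa_n(2\cosh^2R)^{n/2-1}$. Using \eqref{eq:volume}, \eqref{eq:stirling} and the inequalities $\cosh2R\leq2\cosh^2R$ and $\pi e>7$, we obtain
\begin{equation}\label{eq:W}
V_n(2R)\geq(\sqrt2\sinh R)^n\,W\qquad\text{and}\qquad W\geq7n^{-3/2}\lambda^{n/2-1}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \eqref{eq:main} and \eqref{eq:volume} we have $\Delta_n(R)\geq2^{-n/2}\kappa_n/(7n\cosh R)$, and \eqref{eq:stirling} turns this into \eqref{eq:absolute}. By \eqref{eq:main} and \eqref{eq:W},
\[
\Delta_n(R)\,\frac{V_n(2R)}{V_n(R)}\geq\frac W{7n}\geq n^{-5/2}\lambda^{n/2-1},
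\]
which is \eqref{eq:relative}.
\end{proof}

\section{Packings by smaller balls}\label{sec:small}

We now prove Theorem \ref{thm:small}. Given an integer $k\geq1$, define $\tau$ by
\begin{equation}\label{eq:tau}
2\tau^2\sinh^2R=k+1.
\end{equation}
The balls of radius $R$ around the points of $X_\tau$ may overlap. By Lemma \ref{lem:gap}, an overlap forces $-\ip u{u'}<k+1$, and hence $-\ip u{u'}\leq k$. We will see that this rounding saves a factor $(1+1/k)^{n/2}$ in the number of overlaps, up to a polynomial loss.

\subsection{Pairs of null vectors}

For $u\in\calC$ and an integer $j\geq1$, let
\[
\calC_j(u)=\{u'\in\calC:\ip u{u'}=-j\}.
\]
The map $u'\mapsto u'/j+\RR u$ identifies $\calC_j(u)$ with an affine space over the $n$-dimensional Euclidean space $u^\perp/\RR u$. We write $m_u$ for the resulting Lebesgue measure on $\calC_j(u)$. This construction is equivariant under $G$.

In coordinates, suppose that $u=t(x+\mathbf e)$ and let $\bar u=(x-\mathbf e)/(2t)$, so that $\bar u\in\calC$ and $\ip u{\bar u}=-1$. The elements of $\calC_j(u)$ are the vectors
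\begin{equation}\label{eq:param}
u'=j\left(\bar u+y+\tfrac12|y|^2u\right)\quad\text{with } y\in\{x,\mathbf e\}^\perp\cong\RR^n,
\end{equation}
and $m_u$ is Lebesgue measure in the variable $y$.

\begin{lem}\label{lem:pairs}
For every non-negative Borel function $f$ on $\calC\times\calC$,
\[
\EE\sum_{u\in\calP}\ \sum_{u'\in\calP\cap\calC_j(u)}f(u,u')\leq j^n\int_{\calC}\int_{\calC_j(u)}f(u,u')\,dm_u(u')\,d\mu(u).
\]
\end{lem}

\begin{proof}
The expectation and the double integral both define $G$-invariant Radon measures on the set of pairs $(u,u')\in\calC\times\calC$ with $\ip u{u'}=-j$. By Witt's theorem, $G$ is transitive on this set. The first measure is therefore $c$ times the second for some $c\geq0$, and we must show that $c\leq j^n$.

If $u\in\calP$, then $u$ is a primitive null vector of the unimodular lattice $\Lambda$, so $L_u=(\Lambda\cap u^\perp)/\ZZ u$ is a positive definite integral lattice of rank $n$ and covolume $1$. There are finitely many such lattices up to isometry, so their covering radii are bounded by some $b_n$. For $u$ of the form \eqref{eq:coordinates}, the vectors $jy$ that correspond to the elements of $\calP\cap\calC_j(u)$ under \eqref{eq:param} lie in a single translate of $L_u$. By considering Voronoi cells, we see that at most $\kappa_n(jr+b_n)^n$ of these elements satisfy $|y|\leq r$.

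Choose a compact set $K\subset\{u\in\calC:\ip u{\mathbf e}>0\}$ with $\mu(K)>0$, and evaluate both measures on the set where $u\in K$ and $|y|\leq r$. This gives
\[
c\,\kappa_nr^n\mu(K)\leq\kappa_n(jr+b_n)^n\mu(K),
\]
and the claim follows by letting $r\to\infty$.
\end{proof}

\subsection{Overlaps}

Let $\rho=\sigma\tau^n/n$ be the intensity of $X_\tau$. By invariance, there is a constant $P$ such that, for every Borel set $A\subset\HH^n$, the expected number of ordered pairs $(x,x')$ of distinct points of $X_\tau$ with $x\in A$ and $d(x,x')<2R$ is $P\vol(A)$.

\begin{lem}\label{lem:overlaps}
If $\tau$ is given by \eqref{eq:tau}, then $P\leq\rho D$ where $D=n^2k^{n/2+1}W$.
\end{lem}

\begin{proof}
Each of these pairs comes from vectors $u,u'\in\calP$ such that $\ip u{\mathbf e}$ and $\ip{u'}{\mathbf e}$ lie in $(0,\tau]$ and $u'\in\calC_j(u)$ for some $j\in\{1,\dots,k\}$. Fix $j$ and $u=t(x+\mathbf e)$ with $t\leq\tau$. In the coordinates \eqref{eq:param}, we have $\ip{u'}{\mathbf e}=\frac j2(t|y|^2-1/t)$. This lies in $(0,\tau]$ if and only if
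\[
\frac1{t^2}<|y|^2\leq\frac1{t^2}\left(1+\frac{2t\tau}j\right).
\]
By the mean value theorem, the volume of this shell is
\[
\frac{\kappa_n}{t^n}\left[\left(1+\frac{2t\tau}j\right)^{n/2}-1\right]\leq\frac{n\kappa_n\tau}{j\,t^{n-1}}\left(1+\frac{2\tau^2}j\right)^{n/2-1}.
\]
Following Lemmas \ref{lem:mean} and \ref{lem:pairs}, we multiply by $j^n\sigma t^{n-1}$, integrate over $t\in(0,\tau]$ and sum over $j$. The result is
\[
P\leq\sigma n\kappa_n\tau^2\sum_{j=1}^kj^{n/2}(j+2\tau^2)^{n/2-1}.
\]
By \eqref{eq:tau}, we have $j+2\tau^2\leq2\tau^2\cosh^2R$ in each term. Thus $P\leq\sigma n\tau^nk^{n/2+1}W=\rho D$.
\end{proof}

\subsection{The lower bound}

We remove the overlaps by the standard deletion method.

\begin{proof}[Proof of Theorem \ref{thm:small}]
The hypothesis implies that $n\geq20$ and $\lambda<2$. Take $k=\lceil1/\lambda\rceil$. Since $\lambda\geq34/n$, we have $k\leq\max\{1,2/\lambda\}\leq n/17$.

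Mark each point of $X_\tau$ independently with probability $p=\min\{1,1/(2D)\}$, and keep the marked points that have no other marked point at distance less than $2R$. These are the centers of an invariant random packing. By Lemma \ref{lem:overlaps}, their intensity is at least $p\rho-p^2P\geq p\rho/2$. Moreover, \eqref{eq:W} and \eqref{eq:tau} give $\rho V_n(2R)\geq(k+1)^{n/2}W/(7n)$. It follows that
\[
\Delta_n(R)\,\frac{V_n(2R)}{V_n(R)}\geq\min\left\{\frac{(k+1)^{n/2}W}{14n},\ \frac{(1+1/k)^{n/2}}{28\,n^3k}\right\}.
\]
By \eqref{eq:W} and the inequality $k\lambda\geq1$, the first term is at least
\[
\frac{((k+1)\lambda)^{n/2}}{2\lambda n^{5/2}}\geq\frac{(1+1/k)^{n/2}}{4n^{5/2}}.
\]
As $k\leq n/17$, both terms are at least $(1+1/k)^{n/2}/(2n^4)$.

It remains to check that $\frac n2\log(1+1/k)\geq5\cosh^2R$. If $\lambda>1$, then $k=1$ and $\frac n2\log2\geq\frac n4\geq5\cosh^2R$. If $\lambda\leq1$, then $k+1\leq3/\lambda$ and
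\[
\frac n2\log\left(1+\frac1k\right)\geq\frac n{2(k+1)}\geq\frac{n\lambda}6=\frac{2\pi e}3\cosh^2R\geq5\cosh^2R.\qedhere
\]
\end{proof}

\section{Closed manifolds with large embedded balls}\label{sec:closed}

The proof of Theorem \ref{thm:closed} uses the fact that a congruence modulo $\ell$ between two points on a quadric produces a congruence modulo $\ell^2$. This is the mechanism behind the girth bound of Lubotzky, Phillips and Sarnak \cite{LPS} and the systole bound of Buser and Sarnak \cite{BS}. As we only need a large injectivity radius at one point, we can impose the congruence on one vector instead of a whole matrix, which costs much less volume.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $F$ be the real numbers, the complex numbers or the quaternions, and let $f=\dim_\RR F$. In this proof, we use the Hermitian form
\[
\ip vw=-\sqrt2\,\bar v_0w_0+\bar v_1w_1+\dots+\bar v_nw_n
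\]
on $F^{n+1}$, and we write $Q(v)=\ip vv$. The space $Y$ is the set of $F$-lines on which $Q$ is negative, with
\[
\cosh d([v],[w])=\frac{|\ip vw|}{\sqrt{Q(v)Q(w)}}.
\]
A ball of radius $R\geq1$ in $Y$ has volume at least a constant times $e^{hR}$, where $h=f(n+1)-2$.

Let $\mathcal O\subset F$ be the ring of elements whose standard real coordinates lie in $\ZZ[\sqrt2]$. Replacing $\sqrt2$ by $-\sqrt2$ makes the form positive definite, so the matrices over $\mathcal O$ that preserve the form make up a cocompact lattice in its real unitary group \cite{BHC}. By Selberg's lemma, this lattice has a torsion-free subgroup $\Gamma$ of finite index. The group $\Gamma$ acts freely on $Y$.

Let $v=(1,0,\dots,0)$. By Bertrand's postulate, there is an odd prime $\ell$ such that $6\cosh R\leq\ell^2\leq24\cosh R$. Define
\[
\Gamma_\ell=\{\gamma\in\Gamma:\gamma v\equiv v\bmod\ell\}\qquad\text{and}\qquad M=\Gamma_\ell\backslash Y.
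\]

We first bound the volume of $M$. The index of $\Gamma_\ell$ in $\Gamma$ is the size of the orbit of $v$ modulo $\ell$. This orbit consists of solutions to $Q(w)=Q(v)$, which is a diagonal quadratic equation in $h+2$ variables over $\ZZ[\sqrt2]/(\ell)$. That ring has $\ell^2$ elements and is a field or a product of two fields. Once the first $h+1$ variables are chosen, there are thus at most four possibilities for the last one. Consequently,
\[
\vol(M)\leq4\ell^{2(h+1)}\vol(\Gamma\backslash Y)\leq4\,(24e^R)^{h+1}\vol(\Gamma\backslash Y).
\]

Now let $\gamma\in\Gamma_\ell$ be non-trivial and put $w=\gamma v-v$. This is a non-zero vector divisible by $\ell$, so $Q(w)\in\ell^2\ZZ[\sqrt2]$. The Galois conjugate of $\gamma$ preserves the conjugate form, which is positive definite and takes the value $\sqrt2$ at $v$. By the triangle inequality, the conjugate of $Q(w)$ lies in $(0,4\sqrt2]$. The norm of $Q(w)$ is then a non-zero multiple of $\ell^4$, which implies that $|Q(w)|\geq\ell^4/(4\sqrt2)$. On the other hand, if $\delta=d([v],[\gamma v])$, then
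\[
|Q(w)|\leq2|Q(v)|+2|\ip v{\gamma v}|=2\sqrt2\,(1+\cosh\delta)=4\sqrt2\cosh^2(\delta/2).
\]
Hence $\cosh(\delta/2)\geq\ell^2/(4\sqrt2)\geq\cosh R$, that is, $\delta\geq2R$. The open ball of radius $R$ around $[v]$ therefore embeds in $M$, and it occupies a proportion at least $c_Ye^{hR}/e^{(h+1)R}$ of the volume.
\end{proof}

\section{Questions}\label{sec:questions}

Our results leave three natural problems open. The first concerns balls of a fixed size, for which Theorem \ref{thm:small} gives no gain.

\begin{que}
Is there a radius $R$ such that $\Delta_n(R)$ exceeds the covering bound by a factor exponential in $n$?
\end{que}

The factor $(\pi e/n)^{n/2}$ in \eqref{eq:absolute} is, up to polynomial terms, the density of the horoball packing that we cut. It is the reason why $R$ has to be of order $\log n$, and it would disappear if we could start from a much denser packing.

\begin{que}
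Does $\HH^n$ admit invariant random horoball packings of density $e^{-O(n)}$?
\end{que}

Finally, the constructions of Sections \ref{sec:main} and \ref{sec:closed} both lose exactly a factor $e^{-R}$, although no such loss is needed in the hyperbolic plane.

\begin{que}
For fixed $n\geq3$, does $\Delta_n(R)$ stay bounded away from zero as $R\to\infty$? If not, is $e^{-R}$ its true rate of decay?
\end{que}

\end{document}
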